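\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cB{\mathcal B}
\def\cU{\mathcal U}
\def\tr{\operatorname{tr}}

\begin{document}
\title{Invariant circles and unbounded orbits of piecewise linear maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two families of area-preserving maps made of two affine pieces: the
conservative border-collision normal form on the plane, and the piecewise linear
standard map on the cylinder. We prove that both have unbounded orbits for almost all
parameters. In particular, the parameters at which the piecewise linear standard map
has an invariant circle around the cylinder form a closed set of measure zero. The
proofs rest on the symbolic dynamics of rotations and on continuant polynomials.
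\end{abstract}
\maketitle

\section{Introduction}

A smooth area-preserving map close to an integrable twist map has many invariant
circles, and these confine its orbits. Continuous piecewise linear maps, which model
the dynamics near a switching line \cite{diBernardo}, are far too rough for that
theory to apply.

The simplest such maps have two linear pieces:
\begin{equation}\label{eq:F}
F(x,y)=\begin{cases}(ax-y,\,x)& x\geqslant 0\\ (bx-y,\,x)& x\leqslant 0.\end{cases}
\end{equation}
The map $F$ acts on rays as a circle map $f$. Being scale-invariant, it has no twist.
We shall study the two basic ways of adding a twist while keeping two pieces. Both
have the form
\begin{equation}\label{eq:G}
G(x,y)=(g(x)-y,\,x),
\end{equation}
where $g$ is continuous and piecewise linear, with slopes $a$ and $b$.

The \textbf{planar family} is $G=F+(\mu,0)$, with $\mu\neq0$. This is the
border-collision normal form with both determinants equal to one. The
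\textbf{piecewise linear standard map} has $g(x)=2x+s\,p(x)$, with $s>0$. Here $p$ is
the continuous function of period one and mean zero which has slope $-1/\ell$ on an
interval of length $\ell\in(0,1)$, and slope $1/(1-\ell)$ on the rest of a period.
This map acts on the cylinder $\R^2/\Z(1,1)$, with angle $x$ and momentum $x-y$.

The earlier work on invariant circles may be grouped as follows.
\begin{enumerate}
\item[i)] The map $F$ has invariant circles if the rotation number of $f$ is of bounded
type \cite[chapter VIII]{Herman}. It also has them at the points with irrational
rotation number on the critical curves of \cite{RSV}, where the two rays of the line
$x=0$ lie on one orbit \cite{LRII}. Numerical evidence indicates that the parameters
with irrational rotation number have positive measure on every line
$a-b=\mathrm{const}$ \cite{LRIII}.
\item[ii)] The planar map with $(a,b,\mu)=(1,-1,1)$ has infinitely many invariant
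polygons around its fixed point \cite{Devaney}.
\item[iii)] H\'enon and Wisdom \cite{HenonWisdom} observed, in a billiard, that a curve
crossing a line of non-smoothness is generally destroyed, but may survive when two
crossings cancel. Bullett \cite{Bullett} proved that circles of every rotation number
occur in the piecewise linear standard map, and computed ranges of parameters with no
circles. See also \cite{Ostrovski}.
\item[iv)] Chirikov and Vecheslavov \cite{ChirikovVecheslavov} studied diffusion in
that family numerically. Their analysis starts from the expectation that the
parameters with an invariant circle have measure zero.
\end{enumerate}

The basic question is whether confinement by circles has positive probability, as it
does for smooth maps. A count of parameters does not decide it. A circle with a given
symbolic dynamics imposes one condition, but the symbolic dynamics ranges over a
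two-parameter continuum.

We show that the answer is negative for both families. \textit{On every line
$a-b=\mathrm{const}\neq0$, almost every planar map has an unbounded orbit} (theorem
\ref{thm:Plane}). This holds even where $F$ itself has invariant circles, for almost
all such parameters. \textit{For every $\ell$, the values of $s$ at which the piecewise
linear standard map has an invariant circle around the cylinder form a closed set of
measure zero; for all other $s$ there are orbits with unbounded momentum} (theorem
\ref{thm:Cylinder}). This confirms the expectation in iv), and shows that intervals
without circles are dense, down to $s=0$. We also obtain a precise form of the
principle in iii): outside a set of parameters of Hausdorff dimension at most $1/2$,
the two crossings of a circle must lie on the same orbit of the underlying rotation
(theorem \ref{thm:Free}).

The paper is arranged as follows. Section \ref{section:Background} deals with
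rotational words, continuants and the twist. In section \ref{section:Circles} we show
that a map without unbounded orbits has an invariant Lipschitz graph, and that such a
graph places zero at the edge of a spectral gap of a Schr\"odinger operator. The graph
is free or critical, according to its symbolic dynamics. Free graphs are treated in
section \ref{section:Free}, where the growth of continuants is shown to force a strong
arithmetical restriction on the rotation. Critical graphs are treated in section
\ref{section:Critical}, by showing that their parameters form countably many porous
sets. The main theorems are deduced in section \ref{section:Unbounded}. An appendix
contains some elementary computations.

Several tools are borrowed. Proposition \ref{prop:Dichotomy} adapts Birkhoff's theory
of invariant curves \cite{Herman}, the diagonals of Hall \cite{Hall} and the comparison
orbits of Angenent \cite{Angenent} to a degenerate, non-smooth twist. Section
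\ref{section:Critical} uses the Sturmian trace map \cite{BIST} and Goldman's reduction
of traces \cite{Goldman}. The gaps found there reflect the discontinuity of Sturmian
spectra at rational frequencies \cite{BIT}.

\section{Background}\label{section:Background}

We fix a line $\Lambda$ of parameters, with coordinate $s$:
$$
(a,b)=(s+\lambda,\,s)\quad\mbox{(plane)},\qquad
(a,b)=\Bigl(2+\frac{s}{1-\ell},\,2-\frac{s}{\ell}\Bigr),\ s>0\quad\mbox{(cylinder)}.
$$
In both cases $\lambda=a-b\neq0$, and the complete line contains a point $s_*$ at which
$a,b\geqslant2$. The symbols $c$ and $C$ denote positive constants.

\subsection{Rotational words}

Let $\theta$ be irrational and $0<\rho<1$. The \textbf{coding} of $t\in\T=\R/\Z$ has
$n$th letter $a$ if $t+n\theta\in(0,\rho)$, and $b$ if $t+n\theta\in(\rho,1)$. The
closure $\Omega=\Omega(\theta,\rho)$ of the set of codings is a minimal subshift. The
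pair $(\theta,\rho)$ is \textbf{critical} if $\rho\in\Z\theta+\Z$, and \textbf{free}
otherwise. The points $-n\theta$ and $\rho-n\theta$ are the \textbf{marked points} of
time $n$, of the first and second kind. As $t$ increases through them, the $n$th letter
changes from $b$ to $a$ and from $a$ to $b$, respectively.

Let $p_j/q_j$ be the convergents of $\theta$, and $\eta_j=|q_j\theta-p_j|$. Then
\begin{equation}\label{eq:CF}
\frac1{2q_{j+1}}<\eta_j<\frac1{q_{j+1}},\qquad q_{j+2}\geqslant2q_j,\qquad
\eta_{j-1}\geqslant\eta_j+\eta_{j+1}.
\end{equation}
Any $q_j$ consecutive points of an orbit cut $\T$ into arcs of lengths $\eta_{j-1}$ and
$\eta_{j-1}+\eta_j<2/q_j$.

A finite word is \textbf{rotational} if it is an itinerary of some
orientation-preserving circle homeomorphism, with respect to two complementary open
arcs. The cyclic order of $n$ consecutive orbit points is determined by the position of
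the rotation number among the fractions of denominator less than $n$, and by at most
one sign. So there are $O(n^2)$ such orders, and $O(n^4)$ rotational words of length
$n$.

\subsection{Continuants}

We identify letters with the corresponding parameter values. For a word
$w=w_1\cdots w_n$ and a doubly infinite sequence $\omega$, let
$$
M_x=\begin{pmatrix}x&-1\\1&0\end{pmatrix},\qquad M_w=M_{w_n}\cdots M_{w_1},\qquad
(H_\omega u)_n=\omega_nu_n-u_{n+1}-u_{n-1}.
$$
A \textbf{solution} is a sequence $u$ with $H_\omega u=0$, or equivalently the sequence
of vectors $\zeta_n=(u_n,u_{n-1})$, which satisfy $\zeta_{n+1}=M_{\omega_n}\zeta_n$.
This is the linearisation of $G$ along an orbit with itinerary $\omega$.

Let $H_w$ be the $n\times n$ version of $H_\omega$. The \textbf{continuant}
$Q_w=\det H_w$ is the upper left entry of $M_w$; it equals $1$ for the empty word. We
write $Q(i,\cdot)$ for the solution with $u_i=0$ and $u_{i+1}=1$. For $i<j$, the number
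$Q(i,j)=-Q(j,i)$ is the continuant of $\omega_{i+1}\cdots\omega_{j-1}$. For letters
$x,x',y,y'$ and a word $d$, we have (see the appendix)
\begin{align}
\tr M_{x'd}-\tr M_{xd}&=(x'-x)Q_d,\label{eq:OneChange}\\
\tr\bigl(M_{xdy}^{-1}M_{x'dy'}\bigr)&=2-(x'-x)(y'-y)Q_d^2.\label{eq:TwoChanges}
\end{align}

We need three standard facts. For the first see \cite{Johnson,Damanik}; the others are
proved in the appendix.
\begin{enumerate}
\item[(S1)] If $\Omega$ is a minimal subshift, the spectrum $\sigma(\Omega)$ of
$H_\omega$ is the same for all $\omega\in\Omega$. It contains $0$ if and only if some
$\omega\in\Omega$ has a non-zero bounded solution. If it does not, the cocycle
$M_{\omega_0}$ over $\Omega$ is uniformly hyperbolic.
\item[(S2)] Cut $\omega$ into blocks of bounded length. Suppose that, in suitable
unimodular frames of bounded norm, the matrices of the blocks have all entries
$\geqslant c$. Then $\omega$ has no non-zero bounded solution.
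\item[(S3)] If $K$ is a bounded symmetric five-diagonal matrix, then some unit vector
$u$ supported on $n$ consecutive sites has
$\langle Ku,u\rangle\leqslant\inf\sigma(K)+C\|K\|/n^2$.
\end{enumerate}

A parameter $s$ is \textbf{ordinary} if no non-empty word has trace $\pm2$, and there
is $C$ such that $\|H_w^{-1}\|\leqslant(2|w|)^C$ for all non-empty rotational words
$w$. In particular, $Q_w\neq0$ for these words.

\begin{lemma}\label{lma:Ordinary}
The parameters which are not ordinary form a set of Hausdorff dimension zero. At an
ordinary parameter, a sequence whose factors are rotational has no non-zero solution
decaying exponentially in both directions.
\end{lemma}

\begin{proof}
The condition on traces excludes a countable set. Let $|w|=n$, and let $H_*$ be $H_w$
at $s=s_*$, so that $H_*\geqslant cn^{-2}$. Write
$H_w=H_*^{1/2}(I+(s-s_*)K)H_*^{1/2}$, with $K$ symmetric. This shows that the roots
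$s_i$ of $Q_w$ are real, and that the middle factor has eigenvalues
$(s_i-s)/(s_i-s_*)$. Hence
$$
\|H_w^{-1}\|\leqslant Cn^2\bigl(1+|s-s_*|/\textstyle\min_i|s-s_i|\bigr).
$$
The rotational words of length $n$ have $O(n^5)$ roots in all. If the bound on
$H_w^{-1}$ fails for every $C$, then either $s$ is a root, or for each $k$ it lies
within $n^{-k}$ of one of these roots for infinitely many $n$. Such a set has dimension
zero.

Truncating an exponentially decaying solution to $[-n,n]$ gives words with
$\|H_w^{-1}\|\geqslant e^{cn}$, which proves the second statement.
\end{proof}

\subsection{The twist}\label{section:Twist}

\textit{Until section \ref{section:Unbounded} we assume, in the planar case, that the
rotation number of $f$ is irrational.} Then $a,b<2$, and $f$ is a diffeomorphism whose
derivative has bounded variation \cite[theorems 2.1 and 3.1]{LRI}; thus $f$ is minimal.
A change of sign of both coordinates exchanges $a$ and $b$ and reverses $\mu$, so we
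may take $\mu>0$. Moving the fixed point $x=y=\mu/(2-a)$ to the origin and rescaling,
we obtain
$$
g(x)=ax+(b-a)\min(x+1,0).
$$

We introduce coordinates $(\phi,r)$, an oriented area form $[\cdot,\cdot]$ and a vector
field $v$, as follows, where $\iota=\operatorname{sign}(a-b)$ and $z=(x,y)$:
$$
\begin{array}{lllll}
\mbox{plane:}&\phi=\iota\arg(z)/2\pi,&r=-1/|z|,&[\cdot,\cdot]=\iota\det,&v(z)=z;\\[2pt]
\mbox{cylinder:}&\phi=x,&r=x-y,&[\cdot,\cdot]=\det,&v(z)=(0,-1).
\end{array}
$$
The field $v$ points up the \textbf{fibres} $\phi=\mathrm{const}$, and $[v,\xi]>0$ when
$\xi$ points towards increasing $\phi$. The twist $\chi(z)=[v(Gz),DG\,v(z)]$ is
\begin{equation}\label{eq:Twist}
\chi=1\quad\mbox{(cylinder)},\qquad
\chi=\begin{cases}|\lambda x|&x<-1\\0&x>-1\end{cases}\quad\mbox{(plane)}.
\end{equation}
So $\phi\circ G$ is non-decreasing up each fibre, and $\phi\circ G^{-1}$ is
non-increasing. If two points of a fibre have their images on one fibre, then $G$ is
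linear between them and preserves their order.

We fix a lift of $G$, and regard $\phi$ as real. On the plane, let $f_{a,b}$ denote $f$
in the coordinate $\phi$. Along the fibres, $\phi\circ G$ increases from $f_{a,a}$ to
$f_{a,b}$; let $\theta_-$ and $\theta_+$ be the rotation numbers of these two maps. On
the cylinder we put $\theta_\pm=\pm\infty$.

\begin{lemma}\label{lma:Twist}
The following holds.
\begin{enumerate}
\item[i)] $\theta_-<\theta_+$, and the forward orbits in a given bounded set have
$\limsup\phi_n/n$ bounded by a number less than $\theta_+$.
\item[ii)] There are periodic orbits $O_1,O_2,\ldots$ whose rotation numbers
$\theta_j>\theta_-$ increase strictly to $\theta_+$.
\item[iii)] On the plane, there are $N\geqslant2$ and $r_0<0$ such that at each point
$z$ with $r>r_0$ the vectors $DG^{\pm N}v(G^{\mp N}z)$ satisfy $\pm d\phi>dr>0$. Either
letter may be used on the line $x=-1$.
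\end{enumerate}
\end{lemma}

\begin{proof}
On the cylinder i) is clear. For ii), take the orbits $x_n=x_0+jn$ with $p(x_0)=0$. We
now consider the plane.

We prove i). For $|x|\leqslant R$, with $R\geqslant1$, the ratio $g(x)/x$ equals $a$ if
$x>0$, and lies between $a$ and $b'=b+(a-b)/R$ if $x<0$. Hence
$\phi_{n+1}\leqslant f_{a,b'}(\phi_n)$. Now $f_{a,b'}\leqslant f_{a,b}$, strictly on the
left half-plane, which all orbits of $f_{a,b}$ visit. So some iterate of $f_{a,b'}$
lies strictly below that of $f_{a,b}$. As $\theta_+$ is irrational, the rotation number
of $f_{a,b'}$ is smaller than $\theta_+$ \cite[proposition 11.1.9]{KH}. The case $R=1$
gives $\theta_-<\theta_+$.

We prove ii). Let $\theta_-<p/q<\theta_+$. On the ray $x=y>0$, the function
$\phi\circ G^q-\phi-p$ is negative near the origin and positive near infinity, so it
vanishes at some $z$. The reflection $(x,y)\mapsto(y,x)$ conjugates $G$ to $G^{-1}$ and
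fixes both $z$ and $G^qz$. Hence $G^{-q}z=G^qz$, with opposite increments of $\phi$,
and $z$ is periodic with rotation number $p/q$.

We prove iii). By reversibility it suffices to consider the upper sign. Let
$z_n=G^nz$, and let $\zeta$ be the solution with $\zeta_{-N}=z_{-N}$. We have
$z_{n+1}=M_{\omega_n}z_n+(b-a,0)$ if $\omega_n=b$, and $z_{n+1}=M_{\omega_n}z_n$
otherwise. Hence, for fixed $N$, $\zeta_n=z_n+O(1)$ and
$$
[z_0,\zeta_0]=|\lambda|\sum_{n=1}^N\max(-x_{-n},0)+O(1).
$$
The error term allows us to compute $x_{-n}$ with $F$ in place of $G$. So, as
$|z|\to\infty$, the vector $\zeta_0$ has $dr>0$ and
$$
\frac{d\phi}{dr}=\frac{|\lambda|}{2\pi|z|}\sum_{n=1}^N\max(-x_{-n},0)+o(1).
$$
Since $(f^n)'=|z|^2/|F^nz|^2$, Denjoy's inequality shows that $|F^{-n}z|\geqslant c|z|$
for infinitely many $n$. By minimality, each orbit enters the sector $x<-|z|/2$ within
a bounded time. So the sum diverges with $N$ on every ray, and by Dini's theorem it
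diverges uniformly. We choose $N$ large, and then $r_0$ close to $0$.
\end{proof}

In the new coordinates the line $x=-1$ is $r=\cos2\pi\phi$. We take $r_0>-1/2$, so that
in the region $r>r_0$ it consists of two arcs with $|d\phi/dr|<1/2$. On the cylinder we
put $N=2$.

\section{Invariant circles}\label{section:Circles}

By an \textbf{invariant graph} we mean a $G$-invariant circle $r=\gamma(\phi)$ of the
following kind. On the plane, $\gamma>r_0$ and $\gamma$ has Lipschitz constant $1$. On
the cylinder, $\gamma$ has Lipschitz constant $L=1+\max(|a|,|b|)$. In both cases the
graph has exactly two \textbf{break points}, where $g$ changes slope. They divide it
into an $a$-arc and a $b$-arc.

\subsection{Graphs and unbounded orbits}

\begin{proposition}\label{prop:Dichotomy}
If $G$ has no invariant graph, then it has an unbounded forward orbit.
\end{proposition}

\begin{proof}
A \textit{step} is an application of $G$ followed by a descent, possibly trivial, along
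the fibre. Let $S_j$ be the set of points which can be reached from $O_j$ in finitely
many steps. It contains $O_j$, it is forward invariant, and it contains everything
below each of its points.

Suppose first that $S_j$ misses $O_{j+1}$ for infinitely many $j$, and fix a large such
$j$. We shall construct an invariant graph. The complement of $S_j$ contains the
half-fibre above a point of $O_{j+1}$, and all its preimages. Since
$\theta_{j+1}<\theta_+$, one of these preimages contains a compact arc meeting every
fibre. So $S_j$ stays away from the upper end of the annulus. Likewise, since
$\theta_-<\theta_j$, the images of a half-fibre below a point of $O_j$ show that $S_j$
contains a neighbourhood of the lower end.

Let $\bar S$ be the closure of $S_j$, and $\cU$ the interior of $\bar S$. Then
$G\bar S\subset\bar S$, and the difference has zero area (on the cylinder, because $p$
has mean zero). So the open set $\cU\setminus G\bar S$ is empty, and it follows that
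$G\cU=\cU$. Moreover $\cU=\{r<\gamma(\phi)\}$ for some function $\gamma$.

On the cylinder, let $z\in\cU$. The images under $G^{\pm1}$ of the half-fibres below
$G^{\mp1}z$ lie in $\cU$. They leave $z$ to the left and to the right, with slope at
most $L$ in modulus. So $\gamma$ is $L$-Lipschitz.

On the plane, the same argument with $G^{\pm N}$ and lemma \ref{lma:Twist} iii) gives
\begin{equation}\label{eq:Cone}
\gamma(\phi')\geqslant\gamma(\phi)-|\phi'-\phi|
\quad\mbox{whenever the right-hand side exceeds $r_0$}.
\end{equation}
By lemma \ref{lma:Twist} i), the outermost point $z$ of $O_j$ tends to infinity with
$j$. The set $S_j$ contains a curve descending from $z$ transversally to the fibres,
and everything below that curve, so $\cU$ has points arbitrarily close to $z$. Their
orbits follow orbits of $F$ for a long time, and $f$ is minimal. So for large $j$ we
have $\gamma>r_0/2$ on an $|r_0|/4$-dense set of angles. Then \eqref{eq:Cone} shows that
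$\gamma>r_0$ everywhere, and that $\gamma$ is $1$-Lipschitz. In both cases the boundary
of $\cU$ is an invariant graph.

Suppose now that $S_j$ meets $O_{j+1}$ for all $j\geqslant j_0$. We go round $O_j$ many
times, pass to $O_{j+1}$ by finitely many steps, and continue in this way. If we wait
long enough on each orbit, the resulting sequence $\bar z_n=(\bar\phi_n,\bar r_n)$ has
$\liminf\bar\phi_n/n\geqslant\theta_j$ for all $j$. We can therefore choose lifts
$z^j_n=(\phi^j_n,r^j_n)$ of the orbits $O_j$ with $\phi^j_n<\bar\phi_n$ for all
$n\geqslant0$. We shift them far enough to the left that
$\underline\phi_n=\max_j\phi_n^j$ is attained, by finitely many $j$, for each $n$.

An \textit{$n$-diagonal} is an arc which crosses the strip
$\underline\phi_n\leqslant\phi\leqslant\bar\phi_n$ and meets the edges only at its ends,
subject to two conditions. Its right end is at or above $\bar z_n$, and its left end is
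at or below each $z^j_n$ lying on the left edge.

We claim that the image of an $n$-diagonal contains an $(n+1)$-diagonal. By the twist,
the images of its ends have $\phi\leqslant\underline\phi_{n+1}$ and
$\phi\geqslant\bar\phi_{n+1}$. So the image contains an arc which crosses the next strip
and meets the edges only at its ends. Let $Gz$ be the right end of this arc; it lies on
the fibre of $G\bar z_n$. If $\phi(z)<\bar\phi_n$, then $Gz$ is above $G\bar z_n$, by
the monotonicity of $\phi\circ G^{-1}$. Otherwise $z$ is the right end of the
$n$-diagonal, and $G$ preserves the order of $z$ and $\bar z_n$. In either case $Gz$ is
at or above $\bar z_{n+1}$. The left end is compared in the same way with each
$z^j_{n+1}$ on the left edge, using $\phi_n^j\leqslant\underline\phi_n$. The claim is
proved.

Starting from any $0$-diagonal we obtain nested compact arcs, hence a point whose orbit
stays in the strips. This orbit has $\liminf\phi_n/n\geqslant\theta_j$ for all $j$, so
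it is unbounded by lemma \ref{lma:Twist} i).
\end{proof}

\subsection{Tangent vectors}

Let $\Gamma$ be an invariant graph, parametrised by $\phi$. For almost every
$z\in\Gamma$ the orbit $z_n$ avoids the break points, and the vectors
$\xi_n=dz_n/d\phi$ exist and form a solution for its itinerary $\omega$. Since
$\int|\xi_n|\,d\phi$ is the length of $\Gamma$, almost every point has
$|\xi_n|=O(1+n^2)$. We call these points \textit{typical}. Writing $v_n=v(z_n)$, the
Lipschitz property gives
\begin{equation}\label{eq:W}
c|\xi_n|\leqslant W_n:=[v_n,\xi_n]\leqslant C|\xi_n|.
\end{equation}
A \textbf{triple} $(z,\omega,\xi)$ is a limit of the data of typical points, with $\xi$
taken up to a positive factor. The triples form a compact shift-invariant set, and they
satisfy \eqref{eq:W}. The ratios $W_{n+1}/W_n$ are bounded above and below.

Given a triple, every solution may be written as
\begin{equation}\label{eq:Beta}
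\zeta_n=\alpha\frac{v_n}{W_n}+\beta_n\xi_n,\qquad
\beta_n=\frac{[v_n,\zeta_n]}{W_n},\qquad
\beta_{n+1}-\beta_n=\frac{\alpha\chi_n}{W_nW_{n+1}},
\end{equation}
where $\alpha=[\zeta_n,\xi_n]$ is constant and
$\chi_n=[v_{n+1},M_{\omega_n}v_n]\geqslant0$. By \eqref{eq:Twist} and lemma
\ref{lma:Twist} iii), $\chi_n\geqslant c$ at least once in any $N$ consecutive steps.
So for $\alpha=1$ we have $\beta_n-\beta_{n-N}\geqslant c/W_n^2$. This has the following
consequence, with constants depending only on $\Gamma$.
\begin{enumerate}
\item[(T)] If $\alpha>0$ and $\beta_{n-N}\geqslant0$, then $\zeta_n$ lies strictly
between $v_n$ and $\xi_n$, and $[v_n,\zeta_n]\geqslant c|\zeta_n|$. The hypothesis holds
for all $n\geqslant2N$ if the direction of $\zeta_0$ is close enough to that of $v_0$.
Similarly, if $\alpha>0$ and $\beta_{n+N}\leqslant0$, then
$[v_n,\zeta_n]\leqslant-c|\zeta_n|$.
\end{enumerate}

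\begin{proposition}\label{prop:Edge}
Let $\Gamma$ be an invariant graph at an ordinary parameter.
\begin{enumerate}
\item[i)] The rotation number $\theta$ of $\Gamma$ is irrational. The semi-conjugacy
$h:\Gamma\to\T$ to the rotation can be normalised to map the $a$-arc onto $[0,\rho]$,
with $0<\rho<1$.
\item[ii)] Every $\omega\in\Omega=\Omega(\theta,\rho)$ belongs to a triple, and
$0\in\sigma(\Omega)$.
\item[iii)] On the cylinder, $H_\omega\geqslant0$ for $\omega\in\Omega$. On the plane,
there is $\delta>0$ such that $H_\omega+\nu$ is invertible for $\omega\in\Omega$ and
$0<\iota\nu<\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(z,\omega,\xi)$ be typical. The factors of $\omega$ are rotational, so by lemma
\ref{lma:Ordinary} $\xi$ does not decay exponentially in both directions.

We prove i). Suppose that a tail of $\omega$ is periodic. If the matrix of the period
were elliptic, then all solutions would be bounded on that tail, and $W_n$ would be
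bounded above and below. This contradicts \eqref{eq:Beta}, where $\beta_n$ would
diverge. The trace is not $\pm2$, so the matrix is hyperbolic, and the polynomially
bounded solution $\xi$ decays exponentially on that tail. Hence the two tails cannot
both be periodic. But they would be if $\theta$ were rational, or if $h$ collapsed one
of the two arcs.

We prove ii). The sequence $\omega$ differs from an element of $\Omega$ in at most two
places. So its orbit closure contains $\Omega$, which gives the first statement. If
$0\notin\sigma(\Omega)$, then by (S1) $\xi$ would decay exponentially in both
directions.

We prove iii). On the cylinder, $W_n$ is the first component of $\xi_n$. So each
$\omega\in\Omega$ has a positive solution, and $H_\omega\geqslant0$. On the plane, take
a triple for $\omega$ and use the frames $(v_n,\xi_n/W_n)$. By \eqref{eq:Beta}, the
matrix of a block of length $N$ has three entries $\geqslant c$, while the entry taking
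$\xi$ to $v$ is zero. Let $u_n$ be the first component of $\xi_n$. If we add $\nu$ to
all letters, then for the block starting at time $0$ that entry becomes
$$
\frac{\iota\nu}{W_0W_N}\sum_{n=0}^{N-1}u_n^2+O(\nu^2),
$$
and the other entries change by $O(\nu)$. The sum is at least $|\xi_1|^2$. So for small
$\iota\nu>0$ all entries are positive, uniformly over the blocks, and (S2) and (S1)
apply.
\end{proof}

We call $\Gamma$ \textbf{free} or \textbf{critical} according to the pair
$(\theta,\rho)$. If $h$ is injective, critical means that the two break points lie on
one orbit. The next lemma says that a finite amount of symbolic information almost
determines the parameter.

\begin{lemma}\label{lma:Width}
Let $S$ be a set of ordinary parameters. For each $s\in S$ choose an invariant graph,
with subshift $\Omega_s$. Then $S$ is a countable union of sets on each of which the
following holds: if $\Omega_s$ and $\Omega_{s'}$ have the same factors of length $n$,
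then $|s-s'|\leqslant C/n^2$.
\end{lemma}

\begin{proof}
We write $H(s)$ for $H_\omega$ with $\omega\in\Omega_s$, and $H'(s)$ for $H_\omega$ with
$\omega\in\Omega_{s'}$, the letters being evaluated at the indicated parameter.

On the plane, we fix $\delta$ as in proposition \ref{prop:Edge} iii), and confine the
parameters to an interval of length less than $\delta/6$. Let $\nu=\iota\delta/3$. The
lowest points of the spectra of $(H(s)+\nu)^2$ and $(H'(s)+\nu)^2$ are $\nu^2$ and
$(\nu+s-s')^2$. For $u$ supported on $n$ sites, $\|(H(s)+\nu)u\|^2$ depends only on the
letters at those sites. So by (S3) the two numbers differ by at most $C/n^2$, and the
result follows.

On the cylinder, we confine $s<s'$ to a compact subinterval of $(0,\infty)$. We have
$H(s)=H(0)+sV$, where $0\leqslant H(0)\leqslant4$ and $V$ is diagonal with
$|V|\geqslant1$. By (S3) there is a unit vector $u$ on $n$ sites with
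$\langle H(s)u,u\rangle\leqslant C/n^2$. As $H(s)\geqslant0$, we get
$\|H(s)u\|\leqslant C/n$. Hence $\|H(0)u\|\geqslant s-C/n$, and
$\langle H(0)u,u\rangle\geqslant c$ for large $n$. The word supporting $u$ is a factor
of $\Omega_{s'}$, so
$$
0\leqslant\langle H(s')u,u\rangle
=\frac{s'}{s}\langle H(s)u,u\rangle-\frac{s'-s}{s}\langle H(0)u,u\rangle ,
$$
which gives the result.
\end{proof}

\begin{lemma}\label{lma:Growth}
Let $\Gamma$ be a free graph at an ordinary parameter, let $t_0\in\{0,\rho\}$, and let
$d_n$ be the coding of $t_0$ at the times $1,\ldots,n-1$. Then $|Q_{d_n}|\to\infty$
along any sequence $n\to\infty$ for which $t_0+n\theta$ approaches $\{0,\rho\}$.
\end{lemma}

\begin{proof}
Let $e=(0,1)$. We call a triple \textit{transverse} if the solution with $\zeta_0=e$
gives $[v_n,\zeta_n]$ opposite signs at some positive and some negative time. This is
an open condition, and by \eqref{eq:Beta} it implies $\alpha\neq0$. On the cylinder
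$e=-v$, so every triple is transverse.

On the plane, we claim that every triple with $h(z)\in\{0,\rho\}$ is transverse. Let
first $z$ be a break point. The vector $e$ is tangent to the line $x=-1$. So by lemma
\ref{lma:Twist} iii), one of $\pm e$ is a positive combination of $DG^Nv_{-N}$ and
$DG^{-N}v_N$. The solutions through these two vectors have $\alpha>0$, and have
$\beta_{-N}=0$ and $\beta_N=0$, respectively. So the combination $\zeta$ has
$\beta_{-N}<0<\beta_N$, as required. By (T), $|[v_n,\zeta_n]|\geqslant c|\zeta_n|$ for
large $|n|$.

Now let $z'$ be any point with $h(z')=h(z)$. The arcs $h^{-1}(h(z_n))$ are disjoint, so
$|z'_n-z_n|\to0$ as $n\to\pm\infty$. Since $\Gamma$ is free, $z$ and $z'$ have the same
letters at all times $n\neq0$. As $M_ae=M_be$, the sequence $\zeta$ is a solution for
both. So $[v(z'_n),\zeta_n]$ has the sign of $n$ for large $|n|$, and the claim follows.

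By compactness there is $N'$ with the following property. If $h(z)$ is close to $0$ or
$\rho$, then $|[e,\xi_0]|\geqslant cW_0$, and the solution with $\alpha=1$ and $\zeta_0$
parallel to $e$ has $\beta_{-N'}<0<\beta_{N'}$.

Take a triple with $h(z)=t_0$, and a large $n$ with $t_0+n\theta$ close to
$\{0,\rho\}$. Let $\zeta$ and $\zeta'$ be the solutions with $\alpha=1$ which are
parallel to $e$ at times $0$ and $n$. Their Wronskian $[\zeta',\zeta]$ equals
$\beta_j-\beta'_j$ for every $j$. Evaluating it also at time $n$, we find
$$
|Q_{d_n}|=\bigl|[e,\xi_0]\,[e,\xi_n]\bigr|\cdot|\beta_j-\beta'_j|.
$$
We take $j=n-N'$. Since $\beta'_j<0<\beta_{N'}$, equation \eqref{eq:Beta} gives
$$
|Q_{d_n}|\geqslant cW_0W_n\sum_{i=N'}^{n-N'-1}\frac{\chi_i}{W_iW_{i+1}}
\geqslant c'W_0W_n\Sigma_n,\qquad \Sigma_n=\sum_{i=0}^nW_i^{-2}.
$$
Finally $\sum(W_n\Sigma_n)^{-2}=\sum(\Sigma_n-\Sigma_{n-1})/\Sigma_n^2$ converges, so
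$W_n\Sigma_n\to\infty$.
\end{proof}

\section{Free circles}\label{section:Free}

Fix a free graph at an ordinary parameter. Let $\cB(n)$ be the largest number such that
every factor of $\Omega$ of length $n$ contains a sub-word $w$, possibly empty, with
$|Q_w|\geqslant\cB(n)$. The function $\cB$ is non-decreasing and at least $1$. We also
put
$$
m_j=\bigl\lfloor\operatorname{dist}(\rho,q_j^{-1}\Z)/\eta_j\bigr\rfloor .
$$
We show that $\cB$ grows at most polynomially, and yet gains an arbitrarily large factor
every few steps of the continued fraction.

\begin{lemma}\label{lma:Barriers}
The following holds.
\begin{enumerate}
\item[i)] $\cB(n)\leqslant n^C$ for $n\geqslant2$.
\item[ii)] $\cB(q_{j+15})/\cB(q_j)\to\infty$.
\item[iii)] There are $c_j\to\infty$ such that
$\cB(2q_{j+1})\geqslant c_j^{\lfloor m_j/10\rfloor}\cB(q_j)$ for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove i). By (S1), some $\omega\in\Omega$ has a solution with $|u_k|\leqslant2$ for
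all $k$, and $u_0=1$. Choose
$-n-1\leqslant i<i'\leqslant0\leqslant j'<j\leqslant n+1$ such that $|Q(i,i')|$ and
$|Q(j',j)|$ are at least $\cB(n)$. Let $w$ be the word strictly between $i$ and $j$, and
let $y$ be the column of $H_w^{-1}$ at the site $0$. On $[i,0]$ we have
$y=y_{i+1}Q(i,\cdot)$, so $|y_{i+1}|\leqslant\|H_w^{-1}\|/\cB(n)$. The same bound holds
for $y_{j-1}$. Since $u_0=u_iy_{i+1}+u_jy_{j-1}$, we obtain
$\cB(n)\leqslant4\|H_w^{-1}\|$, and the parameter is ordinary.

We prove ii). Let $n=q_j$ and $k=j+6$, so that $q_k\geqslant8n$. There is $m$ with
$|m|\leqslant q_k/2$ such that $m\theta$ is at distance
$\delta\leqslant(\eta_{k-1}+\eta_k)/2$ from $\rho$ in $\T$. As the pair $(\theta,\rho)$
is free, $|m|\to\infty$ with $j$. Thus two marked points of different kinds, of times
$0$ and $|m|$, are at distance $\delta$.

The window $I=[-n,|m|+n]$ has at most $q_k$ elements. So marked points of the same kind
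with times in $I$ are at least $\eta_{k-1}$ apart. Hence no other marked point with time
in $I$ lies between our two points, or in the two flanking open arcs of length
$$
\eta_{k-1}-\delta\geqslant\tfrac12\eta_{k+1}>\frac1{4q_{k+2}}\geqslant\frac2{q_{k+8}};
$$
here we have used \eqref{eq:CF}. On these two arcs, the codings on $I$ are
$$
w=w_-\,x\,d\,y\,w_+,\qquad w'=w_-\,x'\,d\,y'\,w_+,\qquad |w_\pm|=n,\quad
x'-x=y-y'=\pm\lambda .
$$
Every orbit segment of length $q_{k+8}$ enters both arcs. So every factor of length
$q_{k+9}=q_{j+15}$ contains both $w$ and $w'$. The word $d$ is the coding of $0$ or
$\rho$ up to a close approach to the other point. So $|Q_d|\to\infty$, by lemma
\ref{lma:Growth}.

Choose $i_1<i_2\leqslant0$ and $|m|\leqslant i_3<i_4$ delimiting sub-words of $w_-$ and
$w_+$, with $|Q(i_1,i_2)|$ and $|Q(i_3,i_4)|$ at least $\cB(n)$. Let
$$
T=\begin{pmatrix}Q(i_1,i_3)&Q(i_2,i_3)\\Q(i_1,i_4)&Q(i_2,i_4)\end{pmatrix},
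$$
computed for $w$, and let $T'$ be the same matrix computed for $w'$. These are the
matrices of $M_{xdy}$ and $M_{x'dy'}$ with respect to the basis $Q(i_1,\cdot)$,
$Q(i_2,\cdot)$ of solutions on the left, and the coordinates $u_{i_3},u_{i_4}$ on the
right. The basis and the coordinates are the same for both words. Hence, by
\eqref{eq:TwoChanges},
$$
|\det T|=|Q(i_1,i_2)Q(i_3,i_4)|\geqslant\cB(n)^2,\qquad
\tr(T^{-1}T')=2+\lambda^2Q_d^2 .
$$
So some entry of $T$ or $T'$ has modulus at least $\frac12|\lambda Q_d|\,\cB(n)$. This
entry is the continuant of a sub-word of $w$ or $w'$, and ii) follows.

We prove iii). Write $q=q_j$, $\eta=\eta_j$ and $k=\lfloor m_j/10\rfloor$; we may assume
$k\geqslant1$. Let $d$ be the coding of $0$ at the times $1,\ldots,q-1$, and put
$c_j=|\lambda Q_d|/4$. By lemma \ref{lma:Growth}, $c_j\to\infty$.

The sets $q^{-1}\Z$ and $\rho+q^{-1}\Z$ cut $\T$ into arcs of length at least $10k\eta$.
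We take the two arcs adjacent to $0$, and trim $(k+1)\eta$ from both ends of each. The
remaining arcs are longer than $2\eta$. On the window $[-kq,(k+1)q)$, the rotations by
$\theta$ and by $p_j/q$ differ by at most $(k+1)\eta$. So on the trimmed arcs the two
rotations have the same codings, namely $(ad)^{2k+1}$ and $(bd)^{2k+1}$. Every orbit
segment of length $q_{j+1}$ enters both arcs. Moreover $(2k+1)q\leqslant q_{j+1}$,
because $m_j\leqslant1/(2q\eta)$. So every factor of length $2q_{j+1}$ contains both
words.

By \eqref{eq:OneChange}, one of the words $ad$ and $bd$ has trace $x$ with
$|x|\geqslant2c_j$; we may assume $c_j\geqslant1$. We compute continuants in the
periodic sequence generated by this word. Choose $-1\leqslant i<i'\leqslant q$ with
$|Q(i,i')|\geqslant\cB(q)$, and let $y_l=Q(i,i'+lq)$. Then $y_{l+1}+y_{l-1}=xy_l$. So
$|y_l|$ grows by a factor at least $|x|/2$ at each step, in one of the two directions
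from $l=0$. Thus $y_k$ or $y_{-k}$ has modulus at least $c_j^k\cB(q)$. Up to sign, it is
the continuant of a sub-word within the window.
\end{proof}

\begin{theorem}\label{thm:Free}
The parameters in $\Lambda$ for which there is an invariant graph, other than a critical
graph with irrational rotation number, form a set of Hausdorff dimension at most $1/2$.
\end{theorem}

\begin{proof}
By lemma \ref{lma:Ordinary} and proposition \ref{prop:Edge}, it suffices to consider
ordinary parameters with a free graph, within one of the sets of lemma \ref{lma:Width}.

Parts i) and ii) of lemma \ref{lma:Barriers} give $J=o(\log q_J)$. Since
$2q_{j+1}\leqslant q_{j+3}$, we may telescope iii) along each residue class of $j$
modulo $3$. This gives
$$
\sum_{j_0\leqslant j<J}\lfloor m_j/10\rfloor\log c_j\leqslant3\log\cB(2q_J)
\leqslant C\log q_J .
$$
Therefore
\begin{equation}\label{eq:Sparse}
\sum_{j<J}(1+m_j)=o(\log q_J).
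\end{equation}

Fix $\epsilon,\epsilon'>0$, and let $n$ be a power of $2$. We count the sets of factors
of length $n$ which arise from free pairs $(\theta,\rho)$ having an index $J$ with
\begin{equation}\label{eq:Good}
n<q_J\leqslant2n,\qquad\sum_{j<J}(1+m_j)\leqslant\epsilon'\log n .
\end{equation}
There are at most $2^{\epsilon'\log n}$ choices for $J$ and $m_0,\ldots,m_{J-1}$. The
first $J$ partial quotients have product at most $2n$. So they can be chosen in at most
$(2n)^{1+\epsilon}Z^J$ ways, where $Z=\sum_{k\geqslant1}k^{-1-\epsilon}$. Let $k_j$ be
the integer nearest to $q_j\rho$. From $|\rho-k_j/q_j|<(m_j+1)/q_{j+1}$ we see that,
given $k_j$, there are at most $2m_j+4\leqslant4^{1+m_j}$ choices for $k_{j+1}$. So the
number of choices for $(p_J/q_J,k_J)$ is at most
$$
Cn^{1+\epsilon}(8Z)^{\epsilon'\log n}\leqslant Cn^{1+2\epsilon},
$$
provided that $\epsilon'$ is small enough.

The factors of length $n$ are determined by the order of the marked points of times
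$0,\ldots,n-1$. This order is determined by the integers $\lfloor m\theta\rfloor$ and
$\lfloor m\theta+\rho\rfloor$ for $|m|<n$. The former equal $\lfloor mp_J/q_J\rfloor$.
For the latter, $m\theta+\rho$ is within $3/(2q_J)$ of $(mp_J+k_J)/q_J$. So its integer
part is determined unless $mp_J+k_J\equiv0,\pm1\pmod{q_J}$. This happens for at most six
values of $m$, each of which leaves two possibilities. Hence there are
$O(n^{1+2\epsilon})$ sets of factors.

By lemma \ref{lma:Width}, the parameters satisfying \eqref{eq:Good} are covered by
$O(n^{1+2\epsilon})$ sets of diameter $O(n^{-2})$. By \eqref{eq:Sparse}, each of our
parameters satisfies \eqref{eq:Good} for infinitely many $n$. So the dimension is at
most $\frac12+\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

\section{Critical circles}\label{section:Critical}

Let $\Gamma$ be a critical graph at an ordinary parameter. The points $0$ and $\rho$ lie
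on one orbit of the rotation. We choose a point $t_*$ of this orbit which precedes both,
and for which the arc $h^{-1}(t_*)$ is very short compared with the constants in (T).
This is possible because the arcs over an orbit are disjoint. The forward codings
$\omega^\mp$ of $t_*\mp0$ differ in exactly two places, and in opposite senses. Let $d$
be the word between these places, and put $\kappa=|\lambda Q_d|>0$.

Let $p/q<\theta<p'/q'$ be Farey neighbours. Let $A$ be the prefix of $\omega^-$ of
length $q$, and $B$ the prefix of $\omega^+$ of length $q'$. We take $q$ and $q'$ large
enough for both prefixes to include the two places. The first return map to the arc
$$
J=\bigl(t_*-(p'-q'\theta),\ t_*+(q\theta-p)\bigr)
$$
exchanges its two parts on the left and right of $t_*$, with return times $q$ and $q'$.
The points $0$ and $\rho$ are end-points of floors of the two towers. So the two parts
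have itineraries $A$ and $B$, and every $\omega\in\Omega$ is a concatenation of these
words. Moreover $\omega^-$ begins with $AB$, and $\omega^+$ with $BA$.

Passing to the next pair of Farey neighbours replaces $(A,B)$ by $(AB,B)$ or by
$(A,BA)$. The resulting sequence of pairs is the \textbf{path} of $\Gamma$, and $AB$ or
$BA$ is the \textbf{new word}. As $\theta$ is irrational, each member of the pair is
replaced infinitely often.

Let $x,y,z$ be the traces of $M_A,M_B,M_{AB}$. By \eqref{eq:TwoChanges}, the commutator
of $M_A$ and $M_B$ has trace $2+\kappa^2$. So Fricke's identity gives, for every pair of
the path,
\begin{equation}\label{eq:Fricke}
x^2+y^2+z^2-xyz=4+\kappa^2,\quad\mbox{that is,}\quad
(2z-xy)^2=(x^2-4)(y^2-4)+4\kappa^2 .
\end{equation}
The other root of this equation in $z$ is $z'=xy-z$. It is the trace of the word
discarded at the previous step.

We let the matrices act on rays, and measure angles in the sense of $[\cdot,\cdot]$.
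Once lifts of $M_A$ and $M_B$ to the real line of angles are chosen, every later word
$X$ has a lift, and a translation number $\tau(X)$, in radians. We call $X$
\textbf{high} if $\tau(X)=0$, and \textbf{low} if $0<\tau(X)\leqslant\pi$. High words
have trace at least $2$, and low words have trace less than $2$.

\begin{lemma}\label{lma:Traces}
For a suitable choice of lifts, the following holds from some point of the path onwards.
\begin{enumerate}
\item[i)] Each pair consists of a high word and a low word. Thus the new word replaces
the word of its own type.
\item[ii)] High words have trace greater than $\sqrt{4+\kappa^2}$, and low words have
positive trace.
\end{enumerate}
\end{lemma}

\begin{proof}
We start far enough along the path that $q,q'\geqslant2N$ and $h^{-1}(J)$ is very short.
Let $v_*$ be the value of $v$ at a point of $h^{-1}(t_*)$. Consider a triple which
starts in $h^{-1}(J)$, and its successive returns there. By (T), each return maps $v_*$
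into the open sector between $v_*$ and the vector $\xi$ at the point of return. This
sector has opening less than $\pi$.

We choose the lifts of $M_A$ and $M_B$ which advance $v_*$ by an angle in $(0,\pi)$.
Since the vectors $\xi$ are mapped to one another, each lifted sector is mapped into the
next. So every concatenation of $A$ and $B$ read along the orbit advances $v_*$ by an
angle in $(0,\pi)$. Hence each word of the path is high or low. The two words of a pair
cannot both be low. If they were, each would advance all angles by a definite amount,
and a long concatenation would advance $v_*$ by more than $\pi$.

We prove i). First we show that
\begin{equation}\label{eq:SmallRoot}
x,y\geqslant2\quad\Longrightarrow\quad2z<xy .
\end{equation}
Equality is excluded by \eqref{eq:Fricke}, so suppose $2z>xy$. Put $A_0=M_A-\frac x2I$
and $B_0=M_B-\frac y2I$. Their squares are non-negative multiples of $I$. The matrix
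$A_0B_0$ has positive trace $z-xy/2$ and discriminant $\kappa^2$. So it has an
eigenvector $e_1$ with eigenvalue $\nu>0$. The vector $e_2=B_0e_1$ is independent of
$e_1$, since a common eigenvector would give the commutator trace $2$. We have
$$
B_0e_1=e_2,\quad B_0e_2=(y^2/4-1)e_1,\quad A_0e_2=\nu e_1,\quad
A_0e_1=\nu^{-1}(x^2/4-1)e_2 .
$$
In this basis $M_A$ and $M_B$ are non-negative, and any product containing both is
positive. By (S2) and (S1) we get $0\notin\sigma(\Omega)$, contrary to proposition
\ref{prop:Edge}. This proves \eqref{eq:SmallRoot}.

If both words of a pair are high, then \eqref{eq:Fricke} and \eqref{eq:SmallRoot} give
$z\leqslant z'-2\kappa$. If this were so for all pairs, the sum $x+y+z'$ would decrease
by at least $2\kappa$ at each step, which is impossible. So some pair contains a low
word. If that word were discarded, leaving two high words, we would have
$z'<2\leqslant xy/2$ and hence $2z>xy$, contradicting \eqref{eq:SmallRoot}. This proves
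i).

We prove ii). Let $X$ be a new high word, with trace $x$, and let $Y$ be its low
partner. The numbers $y_n=\tr(M_X^nM_Y)$ satisfy
$$
y_{n+1}=xy_n-y_{n-1},\qquad y_{-1}\geqslant2>y_0,\qquad
y_{n-1}y_{n+1}-y_n^2=x^2-4-\kappa^2,
$$
the last by \eqref{eq:Fricke}. As long as $X$ stays in the pair, the new words have
traces $y_1,y_2,\ldots$. Since $X$ is eventually replaced, there is a first
$n_0\geqslant1$ with $y_{n_0}\geqslant2$.

Suppose that $y_n\leqslant0$ for some $0\leqslant n<n_0$, and take the first such $n$.
Then $y_n<y_{n-1}$. From $y_{n+1}-y_n=(x-2)y_n+(y_n-y_{n-1})$, the sequence would
decrease for ever, which is false. So $y_0,\ldots,y_{n_0-1}$ are positive. At the first
index where they attain their minimum we have $y_{n-1}y_{n+1}>y_n^2$, whence
$x^2>4+\kappa^2$. From some point on, all words of the path are covered by this
argument.
\end{proof}

\begin{theorem}\label{thm:Critical}
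The ordinary parameters in $\Lambda$ for which there is a critical invariant graph form
a set of Lebesgue measure zero.
\end{theorem}

\begin{proof}
For each such parameter we choose a graph, and an initial pair $(A,B)$ from which lemma
\ref{lma:Traces} holds. We divide the parameters into countably many classes. Within a
class $S$ we require the following:
\begin{itemize}
\item the initial pair is the same, and so is the position of the high word in it;
\item the lifts of $M_A$ and $M_B$ belong to the same continuous families along
$\Lambda$;
\item $\kappa\geqslant\kappa_0$, for a fixed $\kappa_0>0$;
\item the conclusion of lemma \ref{lma:Width} holds.
\end{itemize}
We show that $S$ has measure zero. In $S$, the path is determined by the types of the
successive new words. The path determines $\Omega$, so by lemma \ref{lma:Width} distinct
parameters have distinct paths.

For each word $X$, the translation number $\tau(X,s)$ is continuous and monotone in $s$,
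in a direction which does not depend on $X$. On the plane, this is because an increase
of $s$ turns all image rays in the same sense. On the cylinder the same is true in the
coordinates $(u_n,(u_n-u_{n-1})/s)$. There each matrix is the product of a constant
matrix and the shear $\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. We
orient $\Lambda$ so that $\tau$ is non-decreasing.

Fix $s_0\in S$. Let $X_1,X_2,\ldots$ be the low new words on its path, and put
$$
s_i=\sup\{s<s_0:\tau(X_i,s)\leqslant0\}<s_0,
$$
with $s_i=-\infty$ if the set is empty. Let $s\in S$, with $s<s_0$. The paths of $s$ and
$s_0$ separate at a new word which has different types at the two parameters. (The words
$AB$ and $BA$ have the same trace and translation number, and we do not distinguish
them.) By monotonicity this word is high at $s$ and low at $s_0$, so it is some $X_k$.

Let $P$ be the trace of $M_{X_k}$, as a function on $\Lambda$. By lemma \ref{lma:Traces}
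ii) we have $0\leqslant\tau<\pi/2$ on $[s,s_0]$. So $P>0$ on this interval, and
$$
P(s)>\sqrt{4+\kappa_0^2},\qquad P(s_k)=2,\qquad P(s_0)>0 .
$$
The polynomial $P+2$ is the determinant of $H_{X_k}$ with antiperiodic boundary
conditions. This matrix is symmetric, affine in the parameter, and positive definite at
$s_*$. As in lemma \ref{lma:Ordinary}, $P+2$ has only real roots, so $\log(P+2)$ is
concave on $[s,s_0]$. It falls by less than $1$ on $[s_k,s_0]$, and on $[s,s_k]$ by at
least
$$
\epsilon_0=\log\frac{2+\sqrt{4+\kappa_0^2}}{4}>0 .
$$
Concavity gives $s_k-s\geqslant\epsilon_0(s_0-s_k)$, that is,
\begin{equation}\label{eq:Gap}
s_0-s\geqslant(1+\epsilon_0)(s_0-s_k).
\end{equation}

Put $\Delta_i=\min_{l\leqslant i}(s_0-s_l)$. If $s\in S$ and $s\leqslant s_0-\Delta_i$,
then one of $X_1,\ldots,X_i$ is not low at $s$, so the paths separate at an index
$k\leqslant i$. By \eqref{eq:Gap}, $S$ therefore misses the interval
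$$
\bigl(s_0-(1+\epsilon_0)\Delta_i,\ s_0-\Delta_i\bigr).
$$
If $\Delta_i\to0$, this shows that $s_0$ is not a point of outer density of $S$. If
$\Delta_i\not\to0$, then \eqref{eq:Gap} shows that $S$ misses a left neighbourhood of
$s_0$, and the conclusion is the same. As $s_0\in S$ is arbitrary, $S$ has measure zero
by Lebesgue's density theorem.
\end{proof}

\section{Unbounded orbits}\label{section:Unbounded}

We now drop the assumption on the rotation number of $f$, and prove the main results.

\begin{theorem}\label{thm:Plane}
Let $\lambda\neq0$ and $\mu\neq0$. For Lebesgue almost every $(a,b)$ on the line
$a-b=\lambda$, the map $G=F+(\mu,0)$ has an unbounded forward orbit. In particular, no
invariant closed curve encloses a sufficiently large disc centred at the origin.
\end{theorem}

\begin{proof}
We may assume that the parameter is ordinary. Among the parameters for which $f$ has
irrational rotation number, those with an invariant graph have measure zero, by theorems
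\ref{thm:Free} and \ref{thm:Critical}. The others have an unbounded orbit, by
proposition \ref{prop:Dichotomy}.

If the rotation number is rational, then $F^qz=\nu z$ for some $q\geqslant1$, $z\neq0$
and $\nu>0$. No word has trace $2$, so $\nu\neq1$, and by reversibility we may assume
$\nu>1$. The derivative of $f^q$ at the ray of $z$ is $\nu^{-2}<1$. So $F^q$ maps a
narrow sector about this ray into a narrower one, and expands lengths there by a factor
greater than $1$. Since $G^q-F^q$ is bounded, the remote points of the sector escape to
infinity under $G^q$.

Finally, the region enclosed by an invariant closed curve is bounded and invariant, so
it cannot contain the initial point of an unbounded orbit.
\end{proof}

\begin{theorem}\label{thm:Cylinder}
Let $0<\ell<1$. Let $\mathcal K$ be the set of $s>0$ for which the piecewise linear
standard map has an invariant closed curve separating the ends of the cylinder.
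\begin{enumerate}
\item[i)] $\mathcal K$ is closed in $(0,\infty)$, and has Lebesgue measure zero.
\item[ii)] If $s\in\mathcal K$, all orbits have bounded momentum. If
$s\notin\mathcal K$, there are orbits along which the momentum tends to $+\infty$
linearly in time, and others along which it tends to $-\infty$ linearly.
\end{enumerate}
\end{theorem}

\begin{proof}
The map commutes with $r\mapsto r+1$. So if $s\in\mathcal K$, the translates of the
curve confine every orbit. By proposition \ref{prop:Dichotomy}, $\mathcal K$ is
therefore the set of parameters with an invariant graph. It has measure zero by theorems
\ref{thm:Free} and \ref{thm:Critical}. It is closed because the graphs are locally
uniformly Lipschitz and may be translated to bounded height.

If $s\notin\mathcal K$, there is an unbounded orbit. The map is the lift of an
area-preserving torus homeomorphism homotopic to a Dehn twist, and its mean vertical
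displacement is zero. For such a lift, either all orbits have uniformly bounded vertical
displacement, or there are points with positive vertical velocity and points with
negative vertical velocity \cite{ATG}. The first alternative is excluded, and ii)
follows.
\end{proof}

By the examples in \cite{Devaney,Bullett}, exceptional parameters exist in both
families. We do not know the Hausdorff dimension of the exceptional sets. The proof of
theorem \ref{thm:Plane} uses monotonicity along the lines $a-b=\mathrm{const}$, and does
not apply to the line $a+b=0$ of area-preserving Lozi maps. It also leaves open the
existence of circles at a moderate distance from the fixed point, which may conceivably
cross the switching line more than twice.

\section*{Appendix: matrix computations}

Let $E_{ij}$ be the matrix units. Identity \eqref{eq:OneChange} follows from
$M_{x'}-M_x=(x'-x)E_{11}$. For \eqref{eq:TwoChanges}, we write
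$$
M_{x'}=\bigl(I+(x'-x)E_{12}\bigr)M_x,\qquad M_{y'}=M_y\bigl(I-(y'-y)E_{21}\bigr).
$$
The trace then equals $2-(x'-x)(y'-y)\tr(M_d^{-1}E_{21}M_dE_{12})$, and the last factor
is $(M_d)_{11}(M_d^{-1})_{22}=Q_d^2$.

For (S2), let $(X,Y)$ be the coordinates of a solution in the frames. If a block has
matrix $(m_{ij})$, then across it the product $XY$ increases by
$$
m_{11}m_{21}X^2+2m_{12}m_{21}XY+m_{12}m_{22}Y^2 .
$$
This form has determinant $m_{12}m_{21}$, so it is uniformly positive definite. A
bounded solution must therefore tend to zero in both directions. Then the monotone
sequence $XY$ vanishes, and so does the solution.

For (S3), let $\psi_k$, $k\in\Z$, be the translates of a tent function supported on $n$
sites, normalised so that $\sum_k\psi_k^2=1$. Then
$$
\sum_k\langle K\psi_ku,\psi_ku\rangle-\langle Ku,u\rangle
=-\frac12\sum_{i,j}K_{ij}u_iu_j\sum_k\bigl(\psi_k(i)-\psi_k(j)\bigr)^2
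=O\bigl(\|K\|\,\|u\|^2/n^2\bigr),
$$
while $\sum_k\|\psi_ku\|^2=\|u\|^2$. It remains to take for $u$ an approximate minimiser
of $\langle Ku,u\rangle$, and to choose the best $\psi_ku$. This is the usual IMS
localisation argument.

\begin{thebibliography}{99}

\bibitem{ATG} S. Addas-Zanata, F. A. Tal and B. A. Garcia, Dynamics of homeomorphisms of
the torus homotopic to Dehn twists, \textit{Ergodic Theory Dynam. Systems} \textbf{34}
(2014) 409--422; arXiv:1111.5561.

\bibitem{Angenent} S. B. Angenent, Monotone recurrence relations, their Birkhoff orbits
and topological entropy, \textit{Ergodic Theory Dynam. Systems} \textbf{10} (1990)
15--41.

\bibitem{BIST} J. Bellissard, B. Iochum, E. Scoppola and D. Testard, Spectral properties
of one dimensional quasi-crystals, \textit{Commun. Math. Phys.} \textbf{125} (1989)
527--543.

\bibitem{BIT} J. Bellissard, B. Iochum and D. Testard, Continuity properties of the
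electronic spectrum of 1D quasicrystals, \textit{Commun. Math. Phys.} \textbf{141}
(1991) 353--380.

\bibitem{diBernardo} M. di Bernardo, C. J. Budd, A. R. Champneys and P. Kowalczyk,
\textit{Piecewise-smooth dynamical systems}, Springer, London (2008).

\bibitem{Bullett} S. Bullett, Invariant circles for the piecewise linear standard map,
\textit{Commun. Math. Phys.} \textbf{107} (1986) 241--262.

\bibitem{ChirikovVecheslavov} B. V. Chirikov and V. V. Vecheslavov, Fractal diffusion in
smooth dynamical systems with virtual invariant curves, arXiv:nlin/0202017 (2002).

\bibitem{Damanik} D. Damanik, Schr\"odinger operators with dynamically defined
potentials, \textit{Ergodic Theory Dynam. Systems} \textbf{37} (2017) 1681--1764.

\bibitem{Devaney} R. L. Devaney, A piecewise linear model for the zones of instability
of an area-preserving map, \textit{Physica D} \textbf{10} (1984) 387--393.

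\bibitem{Goldman} W. M. Goldman, The modular group action on real $SL(2)$-characters of
a one-holed torus, \textit{Geom. Topol.} \textbf{7} (2003) 443--486.

\bibitem{Hall} G. R. Hall, A topological version of a theorem of Mather on twist maps,
\textit{Ergodic Theory Dynam. Systems} \textbf{4} (1984) 585--603.

\bibitem{HenonWisdom} M. H\'enon and J. Wisdom, The Benettin--Strelcyn oval billiard
revisited, \textit{Physica D} \textbf{8} (1983) 157--169.

\bibitem{Herman} M. R. Herman, \textit{Sur les courbes invariantes par les
diff\'eomorphismes de l'anneau}, Ast\'erisque \textbf{103--104} (1983) and \textbf{144}
(1986).

\bibitem{Johnson} R. A. Johnson, Exponential dichotomy, rotation number, and linear
differential operators with bounded coefficients, \textit{J. Differential Equations}
\textbf{61} (1986) 54--78.

\bibitem{KH} A. Katok and B. Hasselblatt, \textit{Introduction to the modern theory of
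dynamical systems}, Cambridge University Press (1995).

\bibitem{LRI} J. C. Lagarias and E. Rains, Dynamics of a family of piecewise-linear
area-preserving plane maps I. Rational rotation numbers, \textit{J. Difference Equ.
Appl.} \textbf{11} (2005) 1089--1108.

\bibitem{LRII} J. C. Lagarias and E. Rains, Dynamics of a family of piecewise-linear
area-preserving plane maps II. Invariant circles, \textit{J. Difference Equ. Appl.}
\textbf{11} (2005) 1137--1163.

\bibitem{LRIII} J. C. Lagarias and E. Rains, Dynamics of a family of piecewise-linear
area-preserving plane maps III. Cantor set spectra, \textit{J. Difference Equ. Appl.}
\textbf{11} (2005) 1205--1224.

\bibitem{Ostrovski} G. Ostrovski, Dynamics of a continuous piecewise affine map of the
square, arXiv:1305.4282 (2013).

\bibitem{RSV} J. A. G. Roberts, A. Saito and F. Vivaldi, Critical curves of a piecewise
linear map, arXiv:2104.07197 (2021).

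\end{thebibliography}
\end{document}
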